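\documentclass[11pt,reqno]{amsart}
\usepackage{amsmath,amssymb,amsthm}

\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\F}{\mathbb F}
\newcommand{\T}{\mathbb T}
\newcommand{\m}{\mathfrak m}
\newcommand{\cc}{\mathfrak c}
\newcommand{\dd}{\mathsf d}
\newcommand{\M}{\mathfrak M}
\newcommand{\RCD}{\mathrm{RCD}}
\newcommand{\Ric}{\mathrm{Ric}}
\newcommand{\scal}{\mathrm{scal}}
\newcommand{\vol}{\mathrm{vol}}
\newcommand{\II}{\mathrm{II}}
\newcommand{\proofpart}[2]{\par\medskip\noindent\fbox{Part #1: #2}\par\nobreak\smallskip}

\newtheorem{thmintro}{Theorem}
\renewcommand{\thethmintro}{\Alph{thmintro}}
\newtheorem{corintro}{Corollary}
\renewcommand{\thecorintro}{\Alph{corintro}}
\theoremstyle{definition}
\newtheorem*{questionintro}{Question}
\newtheorem{Theorem}{Theorem}[section]
\newtheorem{Proposition}[Theorem]{Proposition}
\newtheorem{Lemma}[Theorem]{Lemma}
\newtheorem{Corollary}[Theorem]{Corollary}
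\newtheorem{Definition}[Theorem]{Definition}
\theoremstyle{remark}
\newtheorem{Remark}[Theorem]{Remark}

\begin{document}

\title{Short loops and moduli spaces of positive Ricci curvature}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We show that spaces of metrics with positive Ricci curvature have topology that positive scalar curvature does not see. First, we attach a discrete invariant to certain compact $\RCD(0,N)$ spaces with finite fundamental group: a power residue class of the shortest loop at a typical point. Then, in every dimension $n\geq17$, we construct closed manifolds with arbitrarily many Ricci-positive metrics that are isotopic through metrics of positive scalar curvature, but lie in different connected components of the moduli space of $\RCD(0,n)$-structures. Finally, in every dimension $n\geq5$, we find a closed manifold on which the space of Ricci-positive metrics is non-empty and its inclusion into the space of metrics of positive scalar curvature is not a weak homotopy equivalence.
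\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

A closed manifold that carries one metric with a given curvature bound carries many, and a basic problem is to decide which of them can be deformed into each other without violating the bound. For positive Ricci curvature, Kreck and Stolz \cite{KS} found manifolds whose moduli space has infinitely many components. Later examples include homotopy spheres \cite{Wr}, homotopy projective spaces \cite{DG}, and the families in \cite{Des} (see \cite{TWr} for an introduction). In all these examples the components are told apart by means of Dirac operators, so the metrics remain inequivalent when the condition is relaxed to positive scalar curvature. The classes in higher homotopy groups found in \cite{BEW,BWW} also survive this relaxation. As far as we know, it has remained open whether the two conditions can lead to different topologies on a manifold that admits both.

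For non-negative Ricci curvature there is a second tool, the splitting theorem. Tuschmann and Wiemeler \cite{TWi} used it to produce higher homotopy in moduli spaces. Mondino and Navarro \cite{MN} posed the problem of describing the topology of moduli spaces of $\RCD(0,N)$-structures, and carried this approach over to that setting. Navarro \cite{Nav} showed that these moduli spaces are contractible when $N=2$. However, the splitting theorem gives nothing when the fundamental group is finite, and index theory is not available on $\RCD$ spaces. We know of no earlier example of a disconnected moduli space of $\RCD(0,N)$-structures. This paper answers both parts of the following question affirmatively.

\begin{questionintro}
Can two metrics of positive Ricci curvature be isotopic through metrics of positive scalar curvature, but not through metrics of non-negative Ricci curvature? Can a moduli space of $\RCD(0,N)$-structures be disconnected?
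\end{questionintro}

Section \ref{s:spaces} fixes the spaces under consideration, Section \ref{s:type} defines the invariant, and Section \ref{s:main} states the results.

\subsection{Spaces and moduli spaces}\label{s:spaces}

Let $M$ be a closed smooth $n$-manifold and let $\mathsf C$ be a curvature condition. We write $\mathcal R^{\mathsf C}(M)$ for the space of metrics satisfying $\mathsf C$, with the $C^\infty$ topology, and $\mathcal M^{\mathsf C}(M)$ for its quotient by the diffeomorphism group.

Following \cite{MN}, an \emph{$\RCD(0,N)$-structure} on a compact topological space $X$ is an $\RCD(0,N)$ space $(X,\dd,\m)$ whose distance induces the given topology and whose measure has full support. The moduli space $\M_{0,N}(X)$ is the set of these structures modulo measure-preserving isometries, with the measured Gromov--Hausdorff (mGH) topology, which is metrizable. The assignment $g\mapsto[M,\dd_g,\vol_g]$ defines a continuous map
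\begin{equation}\label{e:forget}
\mathcal M^{\Ric\geq0}(M)\longrightarrow\M_{0,n}(M).
\end{equation}

A space $X$ with an $\RCD(0,N)$-structure has a universal cover $\tilde X$. Its deck group $\overline\pi_1(X)$ is the usual fundamental group when $X$ is a manifold. Every structure on $X$ lifts to an $\RCD(0,N)$-structure $(\tilde X,\tilde\dd,\tilde\m)$, on which $\overline\pi_1(X)$ acts freely by measure-preserving isometries. We need the following special case of \cite[Theorem A]{MN}.

\begin{Theorem}\label{t:MN}
Suppose that $G=\overline\pi_1(X)$ is finite, and that $(X,\dd_i,\m_i)\to(X,\dd_\infty,\m_\infty)$ in the mGH topology, all terms being $\RCD(0,N)$-structures on $X$. Then there are automorphisms $\psi_i$ of $G$ and Borel $\epsilon_i$-isometries $F_i\colon(\tilde X,\tilde\dd_i)\to(\tilde X,\tilde\dd_\infty)$, with $\epsilon_i\to0$, such that $F_i(\eta x)=\psi_i(\eta)F_i(x)$ for all $\eta\in G$, and $F_{i*}\tilde\m_i\to\tilde\m_\infty$ weakly.
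\end{Theorem}

\subsection{The type of a space}\label{s:type}

Let $\ell$ be an odd prime, let $\mu\geq2$ be an integer, and let $p\equiv1\pmod{\ell\mu}$ be a prime. A \emph{$(p,\ell)$-group} is a semidirect product
\[
G=A\rtimes\langle\xi\rangle ,
\]
where $A$ is cyclic of order $p$, the order of $\xi$ is a power of $\ell$, and $\xi$ acts on $A$ as multiplication by an element $\omega\in\F_p^\times$ of order $\ell$. We write $A$ additively. It is a characteristic subgroup of $G$.

A \emph{class} is an orbit in $A\setminus\{0\}$ of the group of $\mu$-th powers in $\F_p^\times$. There are $\mu$ classes, and $\F_p^\times$ permutes them transitively. Since $\omega$ is a $\mu$-th power, conjugation in $G$ preserves each class.

When $A$ acts freely by isometries on a metric space $Y$, we set
\[
|a|_x:=\dd(x,ax),\qquad \sigma(x):=\min_{a\neq0}|a|_x .
\]
An element $a\neq0$ is \emph{shortest at $x$} if $|a|_x=\sigma(x)$. For a class $\cc$, consider the open set
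\[
E_\cc:=\{x\in Y:\ \text{every shortest element at $x$ belongs to }\cc\}.
\]

\begin{Definition}
A compact metric measure space whose universal cover has deck group $G$ \emph{has type $\cc$} if $E_\cc$ carries more than half of the measure of the universal cover.
\end{Definition}

The sets $E_\cc$ are disjoint, so a space has at most one type. An arbitrary metric need not have one.

\subsection{Main results}\label{s:main}

Our first result says that non-negative Ricci curvature forces a type to exist, provided that the dimension is not too large compared with $\ell$.

\begin{thmintro}\label{thmA}
Let $\ell$ be an odd prime, let $1\leq N<2(\ell-1)$, and let $\mu\geq2$. There are infinitely many primes $p\equiv1\pmod{\ell\mu}$ such that the following holds whenever $X$ is compact and $\overline\pi_1(X)$ is a $(p,\ell)$-group.
\begin{itemize}
\item[(i)] Every $\RCD(0,N)$-structure on $X$ has a type $\tau(\dd,\m)$.
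\item[(ii)] In the situation of Theorem \ref{t:MN}, $\psi_i(\tau(\dd_i,\m_i))=\tau(\dd_\infty,\m_\infty)$ for all large $i$.
\end{itemize}
\end{thmintro}

The idea is simple. Conjugation makes $A$ a module over $\Z[e^{2\pi i/\ell}]$, a ring of rank $\ell-1$. Two short loops that satisfy no small relation over this ring would generate orbits growing with exponent $2(\ell-1)$, which the Bishop--Gromov inequality forbids. We choose $p$ so that small relations cannot change the class. The analytic work is to show that the same loops are short at most points.

The next theorem is the main result of the paper.

\begin{thmintro}\label{thmB}
For every $n\geq17$ and $\mu\geq2$, there are a closed smooth $n$-manifold $M$ and metrics $g_1,\dots,g_\mu$ of positive Ricci curvature on $M$ such that:
\begin{itemize}
\item[(i)] $g_1,\dots,g_\mu$ lie in one path component of $\mathcal R^{\scal>0}(M)$;
\item[(ii)] the points $[M,\dd_{g_i},\vol_{g_i}]$ lie in pairwise distinct connected components of $\M_{0,n}(M)$.
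\end{itemize}
\end{thmintro}

Thus the metrics $g_i$ cannot be joined even through singular spaces homeomorphic to $M$. Since \eqref{e:forget} is continuous, we obtain the following consequence for smooth metrics.

\begin{corintro}
For every $n\geq17$ and $\mu\geq2$, there is a closed $n$-manifold $M$ such that each of the maps
\[
\pi_0\mathcal R^{\Ric>0}(M)\to\pi_0\mathcal R^{\scal>0}(M),\qquad
\pi_0\mathcal M^{\Ric>0}(M)\to\pi_0\mathcal M^{\scal>0}(M)
\]
has a fibre with at least $\mu$ elements.
\end{corintro}

If we do not insist on $\pi_0$, the difference between the two conditions appears in much lower dimensions. For a closed Ricci-positive $3$-manifold, in contrast, both spaces are contractible by Hamilton's theorem and \cite{BK}.

\begin{thmintro}\label{thmC}
For every $n\geq5$, there is a closed $n$-manifold $M$ with finite cyclic fundamental group such that $\mathcal R^{\Ric>0}(M)$ is non-empty and the inclusion $\mathcal R^{\Ric>0}(M)\hookrightarrow\mathcal R^{\scal>0}(M)$ is not a weak homotopy equivalence.
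\end{thmintro}

\begin{Remark}
The method needs a large finite fundamental group, and says nothing about simply connected manifolds. We do not know whether Theorem \ref{thmB}(ii) persists in $\M_{0,N}(M)$ for $N>n$. The proof of Theorem \ref{thmC} does not identify the degree in which the two spaces differ.
\end{Remark}

Section \ref{s:prelim} contains the analytic estimate and the geometric constructions. The theorems are proved in Section \ref{s:proofs}. One explicit computation is postponed to the Appendix.

\section{Preliminaries}\label{s:prelim}

In Section \ref{s:disp} we compare the displacement of an isometry at two typical points. Sections \ref{s:remove} and \ref{s:close} give two operations that change the topology of a space while preserving positive curvature and the type. Section \ref{s:model} provides the manifold to which they will be applied. The letters $c$ and $C$ denote positive constants that may change from line to line.

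\subsection{Displacement at typical points}\label{s:disp}

Throughout this section:
\begin{itemize}
\item $(Y,\dd,\m)$ is a compact $\RCD(0,N)$ space, and $\m$ is a probability measure of full support;
\item $A$ is a non-trivial finite abelian group acting freely on $Y$ by measure-preserving isometries.
\end{itemize}
Let $H_t$ be the heat semigroup. Its kernel $h_t$ is positive, symmetric and Lipschitz on $Y\times Y$ \cite{JLZ}. We use the following facts, valid at every point.
\begin{itemize}
\item[(H1)] If $\phi$ is Lipschitz, the slope of $H_t\phi$ is at most $(H_t|\nabla\phi|^2)^{1/2}$ \cite[Section 6]{AGS}.
\item[(H2)] $\|h_t(x,\cdot)-h_t(y,\cdot)\|_{L^1}\leq\dd(x,y)/\sqrt{2t}$. This is dual to the Lipschitz regularization estimate in \cite[Section 6]{AGS}.
\item[(H3)] $H_t(\dd(x,\cdot)^2)\leq\dd(x,\cdot)^2+2Nt$, by Laplacian comparison \cite{Gi}.
\item[(H4)] $\int|\nabla\log h_t(x,\cdot)|^2h_t(x,\cdot)\,d\m\leq N/2t$, by integration of the Li--Yau inequality \cite{GM,Ji}.
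\end{itemize}

The next estimate is in the spirit of the results of Kapovitch and Wilking \cite{KW} on moving one good point to another, which were extended to $\RCD$ spaces in \cite{DSZZ}. Smoothing a distance function by the heat flow and controlling the error along a geodesic is an idea of Colding and Naber \cite{CN}. Our proof avoids flows of vector fields.

\begin{Proposition}\label{p:comp}
Let $L:=\sqrt{128N}$. For every $r>0$ and every integer $J\geq1$, the set
\[
\mathcal B_J(r):=\{(x,y)\in Y\times Y:\ |a|_x\leq r\text{ and }|a|_y\geq L^Jr\text{ for some }a\in A\}
\]
has $\m\otimes\m$-measure at most $2^{14}N^2/J$.
\end{Proposition}

\begin{proof}
\proofpart{I}{Measuring distance by overlap}
For $z,z'\in Y$, put $u=h_t(z,\cdot)$ and $v=h_t(z',\cdot)$, and define
\[
\Xi_t(z,z'):=\int\frac{uv}{u+v}\,d\m .
\]
The integrand lies between $\frac12\min(u,v)$ and $\min(u,v)$. If $\dd(z,z')\leq\sqrt t$, then (H2) gives $\int\min(u,v)\geq1/2$. If $\dd(z,z')\geq L\sqrt t$, every point is at distance at least $L\sqrt t/2$ from $z$ or from $z'$. In that case (H3) and Markov's inequality give $\int\min(u,v)\leq16N/L^2$. Hence
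\begin{equation}\label{e:overlap}
\dd(z,z')\leq\sqrt t\ \Rightarrow\ \Xi_t(z,z')\geq\tfrac14,\qquad
\dd(z,z')\geq L\sqrt t\ \Rightarrow\ \Xi_t(z,z')\leq\tfrac18 .
\end{equation}

\proofpart{II}{Variation along a geodesic}
For $x\in Y$, define the $A$-invariant functions
\[
\varphi_x:=\tfrac12\dd(\cdot,Ax)^2,\qquad e_{x,t}:=\varphi_x+Nt-H_t\varphi_x .
\]
Since $\varphi_x$ is the minimum of the functions $\frac12\dd(\cdot,ax)^2$, (H3) gives $e_{x,t}\geq0$. Also $\int e_{x,t}\,d\m=Nt$. Therefore the non-negative function
\[
\mathcal E_t(x,y):=64N\Big(\frac{e_{x,t}(y)}t+\frac{e_{y,t}(x)}t+2N\Big)
\]
has mean $256N^2$ on $Y\times Y$.

Suppose that $D:=\dd(Ax,Ay)>0$, and let $\gamma\colon[0,D]\to Y$ be a unit speed geodesic from a point of $Ax$ to $y$. Then $\dd(\gamma(s),Ax)=s$ and $\dd(\gamma(s),Ay)=D-s$. Fix $a\in A$ and set $\Xi(s):=\Xi_t(\gamma(s),a\gamma(s))$. We claim that
\begin{equation}\label{e:energy}
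D\int_0^D\Xi'(s)^2\,ds\leq\mathcal E_t(x,y).
\end{equation}

Write $\varphi=\varphi_x$, $e(s)=e_{x,t}(\gamma(s))$, $u_s=h_t(\gamma(s),\cdot)$ and $v_s=h_t(a\gamma(s),\cdot)$. The curve $s\mapsto u_s$ is Lipschitz in the supremum norm, hence differentiable in $L^2(\m)$ at almost every $s$. Fix such an $s>0$. On Lipschitz functions, consider the linear functional and the Hilbertian seminorm
\[
\mathcal L(\phi):=\int\phi\,\partial_su_s\,d\m=\frac d{ds}H_t\phi(\gamma(s)),\qquad
\|\phi\|_u^2:=\int|\nabla\phi|^2u_s\,d\m .
\]
By (H1), $\mathcal L$ is represented by a vector $\mathbf v$ of norm at most $1$ in the Hilbert completion. We have $H_t\varphi(\gamma(s))=s^2/2+Nt-e(s)$ and $|\nabla\varphi|^2\leq2\varphi$. Thus $\mathcal L(\varphi)=s-e'$ and $\|\varphi\|_u^2\leq s^2+2Nt-2e$. Expanding the square, we get
\[
\Big\|\mathbf v-\frac\varphi s\Big\|_u^2\leq2\Big(\frac es\Big)'+\frac{2Nt}{s^2}=:\varepsilon(s)^2 .
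\]
Consequently,
\begin{equation}\label{e:transport}
\Big|\int\phi\,\partial_su_s\,d\m-\frac1s\int\langle\nabla\phi,\nabla\varphi\rangle u_s\,d\m\Big|\leq\varepsilon(s)\|\phi\|_u .
\end{equation}
Since $\varphi$ is $A$-invariant, \eqref{e:transport} also holds with $v_s$ in place of $u_s$, with the same $\varphi$ and $\varepsilon$.

Drop the index $s$ and put $w=u/(u+v)$. Then
\[
\Xi'=\int(1-w)^2\,\partial_su\,d\m+\int w^2\,\partial_sv\,d\m .
\]
Apply \eqref{e:transport} to both integrals. The main terms cancel, because $(1-w)u=wv$ implies $u\nabla(1-w)^2+v\nabla w^2=0$. For the error terms, note that $\nabla w=w(1-w)\nabla\log(u/v)$ and $(1-w)u=wv\leq\min(u,v)$. By (H4), both $\|(1-w)^2\|_u^2$ and $\|w^2\|_v^2$ are at most
\[
4\int|\nabla\log u-\nabla\log v|^2\min(u,v)\,d\m\leq\frac{8N}t .
\]
Hence $\Xi'^2\leq32N\varepsilon^2/t$. Since $e\geq0$,
\[
\int_{D/2}^D\varepsilon^2\,ds\leq\frac2D\big(e_{x,t}(y)+Nt\big).
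\]
This bounds the part of the integral in \eqref{e:energy} over $[D/2,D]$. Reversing $\gamma$ and using $\varphi_y$ bounds the other half, and \eqref{e:energy} follows.

\proofpart{III}{Crossing many scales}
Let $(x,y)\in\mathcal B_J(r)$, with witness $a$. As $A$ is abelian, $|a|_\cdot$ is $A$-invariant. So $D>0$, and the continuous function $s\mapsto|a|_{\gamma(s)}$ starts at a value at most $r$ and ends at a value at least $L^Jr$. For $0\leq j\leq J$, let $s_j$ be the first time at which it equals $L^jr$, and put $t_j=L^{2j}r^2$.

By \eqref{e:overlap}, $\Xi_{t_j}(\gamma(s),a\gamma(s))$ drops by at least $1/8$ on $[s_j,s_{j+1}]$. Using \eqref{e:energy} and the Cauchy--Schwarz inequality twice, we find
\[
\frac J8\leq\sum_{j<J}\Big(\frac{s_{j+1}-s_j}D\Big)^{1/2}\mathcal E_{t_j}(x,y)^{1/2}\leq\Big(\sum_{j<J}\mathcal E_{t_j}(x,y)\Big)^{1/2}.
\]
The last sum does not depend on $a$, and its mean is $256N^2J$. Markov's inequality concludes the proof.
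\end{proof}

\begin{Corollary}\label{c:short}
For every $k\geq1$ there is $\Lambda=\Lambda(N,k)$ with the following property. Let $\xi_1,\dots,\xi_k$ be measure-preserving isometries of $Y$ that normalize $A$. Then there are a point $y\in Y$ and a set $U\subset Y$ with $\m(U)\geq3/4$ such that, for all $x\in U$, all $a\in A$ and all $i$,
\[
|a|_x\leq2\sigma(x)\quad\Longrightarrow\quad|\xi_ia\xi_i^{-1}|_y\leq\Lambda\sigma(y).
\]
\end{Corollary}

\begin{proof}
Choose $J$ with $2^{14}N^2/J\leq\eta:=1/(4k+32)$, and put $\Lambda_0=L^J$. Let $r$ be a median of $\sigma$. We have
\[
\{\sigma\leq r\}\times\{\sigma\geq\Lambda_0r\}\subset\mathcal B_J(r),\qquad
\{\sigma\leq r/\Lambda_0\}\times\{\sigma\geq r\}\subset\mathcal B_J(r/\Lambda_0).
\]
So the set $\Omega:=\{r/\Lambda_0<\sigma<\Lambda_0r\}$ has measure at least $1-4\eta$. The pairs $(x,y)\in\Omega\times\Omega$ such that $(x,\xi_i^{-1}y)\notin\mathcal B_J(2\Lambda_0r)$ for all $i$ form a set of measure at least $1-(8+k)\eta=3/4$. Choose $y$ whose slice $U$ has measure at least $3/4$. If $x\in U$ and $|a|_x\leq2\sigma(x)$, then
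\[
|\xi_ia\xi_i^{-1}|_y=|a|_{\xi_i^{-1}y}<2\Lambda_0^2r<2\Lambda_0^3\sigma(y).\qedhere
\]
\end{proof}

Finally, the balls of radius $\sigma(y)/2$ about the points of $Ay$ are disjoint and have equal measure. The Bishop--Gromov inequality therefore gives
\begin{equation}\label{e:pack}
\#\{a\in A:\ |a|_y\leq R\sigma(y)\}\leq(2R+1)^N\qquad(y\in Y,\ R>0).
\end{equation}

\subsection{Removing a disc}\label{s:remove}

For a metric $g$ and a smooth function $f$ on a manifold $W$, the Bakry--\'Emery tensor is
\[
\Ric_f^q:=\Ric+\nabla^2f-\tfrac1q\,df\otimes df .
\]

\begin{Definition}
A pair $(g,f)$ on a compact connected manifold $W$ is \emph{admissible} if $\Ric_f^2>0$ and the boundary, which may be empty, is strictly convex. Its type, if it has one, is that of $(W,\dd_g,e^{-f}\vol_g)$.
\end{Definition}

\begin{Remark}\label{r:fatou}
The set $E_\cc$ is defined by a strict inequality between displacements. Consider a sequence of spaces whose displacement functions converge almost everywhere and whose normalized measures converge in total variation. By Fatou's lemma, if the limit has type $\cc$, then so do all but finitely many terms.
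\end{Remark}

The constructions of this section and the next go back to the surgeries of Sha and Yang \cite{SY} and Anderson \cite{An}, which use a small sphere factor. For the relation between weights and sphere factors see \cite{Lo03}, and for weighted surgery on round totally geodesic spheres see \cite{RT}. We need a version that imposes no condition on the geometry of the submanifold, and in which the parameter $q=2$ stays fixed. It rests on the following model, which is constructed in the Appendix.

\begin{Lemma}\label{l:model}
Let $j\geq0$, $m\geq2$ and $\nu=(m-1)/2$. There are $r_0>0$ and smooth functions $\mathsf a\geq1$, $\mathsf b\geq1$ and $\mathsf f$ of $r\in[r_0,\infty)$ with the following properties. On $\R^j\times\{y\in\R^{m+1}:r=|y|\geq r_0\}$, let $\bar g=\mathsf a^2dx^2+\mathsf b^2dy^2$. Then:
\begin{itemize}
\item[(i)] the $i$-th derivatives of $\mathsf a-1$, $\mathsf b-1$ and $\mathsf f$ are $O(r^{-\nu-i})$, for every $i\geq0$;
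\item[(ii)] the pair $(\bar g,\mathsf f)$ satisfies $\Ric^2_{\mathsf f}\geq c\,r^{-2-\nu}\bar g$;
\item[(iii)] the boundary $\{r=r_0\}$ is strictly convex.
\end{itemize}
\end{Lemma}

\begin{Proposition}\label{p:remove}
Let $(g,f)$ be admissible on $W$. Let $Z\subset W$ be an interior point or a neatly embedded disc, of codimension at least $3$. Let $W'$ be obtained by deleting an open tubular neighbourhood of $Z$ and rounding corners. Then $W'$ carries an admissible pair. If $(g,f)$ has type $\cc$, the new pair can be chosen of type $\cc$.
\end{Proposition}

\begin{proof}
\proofpart{I}{Inserting the model}
Let $j=\dim Z$, and let $m+1$ be the codimension. After an isotopy, $Z$ meets $\partial W$ orthogonally. Choose a tubular neighbourhood $Z\times D^{m+1}$ that meets $\partial W$ in $\partial Z\times D^{m+1}$, and in which $g=g_Z+dy^2$ along $Z\times\{0\}$. Put $r=|y|$. Fix a small $r_1>0$ and a cut-off function $\chi(r)\in[0,1]$, equal to $1$ for $r\leq r_1$ and to $0$ for $r\geq2r_1$. For small $\delta>0$, define on $W\setminus\{r<r_0\delta\}$
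\[
g':=g+\chi\big[(\mathsf a^2-1)g_Z+(\mathsf b^2-1)dy^2\big],\qquad f':=f+\chi\mathsf f,
\]
where $\mathsf a,\mathsf b,\mathsf f$ are evaluated at $r/\delta$. Then $g\leq g'\leq Cg$ and $|f'-f|\leq C$. Moreover, $(g',f')\to(g,f)$ smoothly on compact subsets of $W\setminus Z$ as $\delta\to0$.

Consider a point with $r_0\delta\leq r\leq r_1$, and put $\lambda=(\delta/r)^\nu$. Take coordinates on $Z$ in which $g_Z$ is Euclidean at that point, and rescale all coordinates and metrics so that lengths are divided by $r$. After subtracting a constant from $f$, the $2$-jet of $(g,f)$ is $\mathcal J_0+O(r)$, where $\mathcal J_0$ is the flat jet. The $2$-jet of $(g'-g,f'-f)$ is $\mathcal K_0+O(r\lambda)$, where $\mathcal K_0=O(\lambda)$ and $\mathcal J_0+\mathcal K_0$ is the jet of the rescaled model. All these jets stay in a compact set. So every smooth function $\mathcal P$ of the jet satisfies
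\begin{equation}\label{e:jets}
\mathcal P(g',f')-\mathcal P(g,f)=\mathcal P(\mathcal J_0+\mathcal K_0)-\mathcal P(\mathcal J_0)+O(r\lambda).
\end{equation}
Apply this to the Bakry--\'Emery tensor, use Lemma \ref{l:model}(ii), and scale back:
\[
\Ric^2_{f'}(g')\geq\Ric^2_f(g)+(c-Cr)\,\lambda r^{-2}g .
\]
The constants do not depend on $r_1$ or $\delta$, so we may fix $r_1$ with $Cr_1\leq c/2$. On $\{r\geq r_1\}$ the perturbation tends to zero smoothly. Hence, for small $\delta$, the tensor $\Ric^2_{f'}(g')$ is positive everywhere, and it is at least $c\lambda r^{-2}g$ on $\{r\leq r_1\}$.

\proofpart{II}{The boundary}
By Lemma \ref{l:model}(iii) and the same rescaling, the new face $\{r=r_0\delta\}$ satisfies $\II\geq c\delta^{-1}g$. If $Z$ is a point, this proves admissibility.

Otherwise, apply \eqref{e:jets} to the second fundamental form of $\partial W$, in coordinates where $\partial Z$ is a hyperplane. The corresponding hyperplane is totally geodesic both in the flat metric and in the model. After scaling back, the second fundamental form of $\partial W$ has therefore changed by $O(\lambda)$. So there is a constant $R$, independent of $\delta$, such that $\partial W$ is strictly convex where $r\geq R\delta$, and satisfies $\II\geq-Cg$ elsewhere.

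Let $t$ be the $g$-distance to $\partial W$. Choose a cut-off function $\beta\geq0$, equal to $1$ on $[r_0,R]$ and to $0$ on $[2R,\infty)$. Choose a compactly supported function $\kappa$ with $\kappa(0)=0$ and $\kappa'(0)=-1$. Replace $g'$ by $e^{2\phi}g'$, where
\[
\phi:=C_1\,\delta\,\beta(r/\delta)\,\kappa(t/\delta).
\]
On $\partial W$, the function $\phi$ vanishes and its outward normal derivative is at least $cC_1\beta$. A large $C_1$, independent of $\delta$, thus makes $\partial W$ strictly convex.

After rescaling lengths by $1/\delta$, the function $\phi$ is $O(\delta)$ in $C^2$. On its support, the rescaled Bakry--\'Emery tensor and the second fundamental form of the new face have positive lower bounds independent of $\delta$. So both remain positive for small $\delta$.

The two strictly convex faces meet transversally. Near the corner, each has a defining function with positive definite Hessian. A regularized maximum of these functions rounds the corner in an arbitrarily small neighbourhood and keeps strict convexity.

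\proofpart{III}{The type}
Deleting $Z$ does not change the fundamental group. The new metrics are at least $(1-o(1))g$ as $\delta\to0$, and any path with endpoints off $Z$ can be pushed off $Z$ with an arbitrarily small increase in length. So the displacement functions converge to the original ones at every point not lying over $Z$. The weighted volumes converge in total variation, by dominated convergence. Remark \ref{r:fatou} concludes the proof.
\end{proof}

\subsection{Closing up with small spheres}\label{s:close}

\begin{Proposition}\label{p:close}
Let $W$ be compact and connected with non-empty boundary, let $q\geq2$, and let $M=\partial(W\times D^{q+1})$. Given finitely many admissible pairs $(g_i,f_i)$ on $W$, there are metrics $\hat g_i$ of positive Ricci curvature on $M$ that lie in one path component of $\mathcal R^{\scal>0}(M)$. If $(g_i,f_i)$ has type $\cc_i$, then $\hat g_i$ can be chosen of type $\cc_i$, under the identification $\pi_1(M)=\pi_1(W)$.
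\end{Proposition}

\begin{proof}
\proofpart{I}{A family of hypersurfaces}
Let $(g,f)$ be any pair on $W$, and put $u=e^{-f/q}$. Let $\rho$ be a smooth function that is positive in the interior and vanishes on $\partial W$ with non-zero differential. In $W\times\R^{q+1}$ with the metric $\hat g=g+u^2dz^2$, consider the zero set $M_\epsilon$ of
\[
\mathcal F:=\epsilon^{-2}|z|^2-\rho .
\]
Fix one such function $\rho_0$ and realize $M$ as $\{|z|^2=\rho_0\}$. The map $(x,z)\mapsto(x,\epsilon\sqrt{\rho/\rho_0}\,z)$ identifies $M$ with $M_\epsilon$, smoothly in all the data.

The second fundamental form of $M_\epsilon$ is $\mathcal S/\mathcal N$, where $\mathcal S$ is the restriction of $\hat\nabla^2\mathcal F$ to $TM_\epsilon$ and $\mathcal N=|\hat\nabla\mathcal F|$. Using $d(\epsilon^{-2}|z|^2)=d\rho$ on $TM_\epsilon$, we compute
\begin{align*}
\mathcal S&=\big(2\epsilon^{-2}-u\langle\nabla u,\nabla\rho\rangle\big)dz^2-\nabla^2\rho-d\rho\otimes d\log u-d\log u\otimes d\rho,\\
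\mathcal N^2&=4\rho\,\epsilon^{-2}u^{-2}+|\nabla\rho|^2\leq C\epsilon^{-2}.
\end{align*}
If $\mathbf n$ is the unit normal, the Gauss equation reads
\begin{equation}\label{e:gauss}
\Ric_{M_\epsilon}(X,X)=\mathcal A(X)+\mathcal N^{-2}\big((\operatorname{tr}\mathcal S)\mathcal S-\mathcal S^2\big)(X,X),
\end{equation}
where $\mathcal A(X)=\widehat{\Ric}(X,X)-\hat R(X,\mathbf n,\mathbf n,X)$. The curvature of $\hat g$ is bounded and does not depend on $\epsilon$.

We have $\mathcal S=2\epsilon^{-2}dz^2+O(1)$. The form $dz^2$ is non-negative on $TM_\epsilon$, and at least $q\geq2$ of its eigenvalues are bounded below by a positive constant. Hence $(\operatorname{tr}\mathcal S)^2-|\mathcal S|^2\geq c\epsilon^{-4}$ for small $\epsilon$, and
\begin{equation}\label{e:psc}
\scal_{M_\epsilon}\geq c\epsilon^{-2}-C .
\end{equation}
This estimate is uniform over compact families of triples $(g,f,\rho)$.

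\proofpart{II}{Ricci curvature}
Now let $(g,f)$ be admissible, and let $t$ be the distance to $\partial W$. For small $t_0>0$, take $\rho=1-\eta(t)$, where
\[
\eta(t)=\exp\Big(\frac1{t_0}-\frac1{t_0-t}\Big)\ \text{ for }t<t_0,\qquad \eta(t)=0\ \text{ for }t\geq t_0 .
\]
Then $-\nabla^2\rho=\eta''dt^2+|\eta'|\,\II_t$, where $\II_t>0$ is the second fundamental form of the level sets of $t$. Moreover, $\eta''\geq t_0^{-2}(1-2t_0)|\eta'|$. For small $t_0$, these two terms absorb the terms containing $d\log u$. Fix such a $t_0$. For small $\epsilon$ we obtain
\[
\mathcal S\geq\epsilon^{-2}dz^2+c|\nabla\rho|\,g\geq0 .
\]
At least two eigenvalues of $\mathcal S$ exceed $c\epsilon^{-2}$, so $(\operatorname{tr}\mathcal S)\mathcal S-\mathcal S^2\geq c\epsilon^{-2}\mathcal S$.

Write $X=X_W+X_z$, and let $\vartheta=|\nabla\rho|/\mathcal N\leq1$ be the length of the $W$-component of $\mathbf n$. Since $\mathcal N\leq C/\epsilon$, the last term of \eqref{e:gauss} is at least
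\[
c\epsilon^{-2}|X_z|^2+c\epsilon^{-1}\vartheta|X_W|^2 .
\]
When $\vartheta=0$ and $X_z=0$, the warped product formulas give
\[
\mathcal A(X)=\big(\Ric-q\,u^{-1}\nabla^2u\big)(X,X)=\Ric_f^q(X,X)\geq\Ric_f^2(X,X).
\]
In general, therefore, $\mathcal A(X)\geq c|X_W|^2-C\vartheta|X_W|^2-C|X_z|^2$. Adding the two bounds shows that $\Ric_{M_\epsilon}>0$ for all small $\epsilon$.

\proofpart{III}{The type and the isotopy}
The projection $M_\epsilon\to W$ is $1$-Lipschitz. A path in the interior of $W$ lifts to $M_\epsilon$ with $z/|z|$ constant, and the length of the lift tends to that of the path as $\epsilon\to0$. So the displacement functions of $M_\epsilon$, which depend only on the point of $\tilde W$, converge to those of $W$ in the interior. The volume of $M_\epsilon$ projects to a constant multiple of
\[
\rho^{q/2}\Big(1+\frac{\epsilon^2u^2|\nabla\rho|^2}{4\rho}\Big)^{1/2}e^{-f}\vol_g .
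\]
This is as close to $e^{-f}\vol_g$ in total variation as we wish, if first $t_0$ and then $\epsilon$ is small. By Remark \ref{r:fatou}, the type is preserved.

Carry out this construction for each $(g_i,f_i)$, obtaining functions $\rho_i$. The convex combinations of the triples $(g_i,f_i,\rho_i)$ form a compact family. By \eqref{e:psc}, for a common small $\epsilon$ they define metrics of positive scalar curvature on $M$ that connect all the $\hat g_i$.
\end{proof}

\subsection{A manifold with metacyclic fundamental group}\label{s:model}

\begin{Proposition}\label{p:M0}
Let $\ell$ be an odd prime and let $p\equiv1\pmod\ell$ be a prime. There is a closed $(\ell+4)$-manifold $M_0$ of positive Ricci curvature such that $\pi_1(M_0)$ is a $(p,\ell)$-group and $\pi_2(M_0)=0$.
\end{Proposition}

\begin{proof}
Remove a point from the round lens space $S^3/(\Z/\ell)$ by Proposition \ref{p:remove}, apply Proposition \ref{p:close} with $q=2$, and pass to the universal cover. We obtain a simply connected Ricci-positive $5$-manifold $B$ with an isometry $\xi_0$ that generates a free action of $\Z/\ell$. The group $\Gamma:=H_2(B;\Z)$ equals the second homology of $S^3$ minus $\ell$ cyclically permuted balls. Hence $\Gamma\cong\Z[\zeta]$, where $\zeta=e^{2\pi i/\ell}$ and $\xi_0$ acts by $\zeta$.

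Put $\mathfrak t=\Gamma\otimes\R$ and $\T=\mathfrak t/\Gamma$. Let $P\to B$ be the principal $\T$-bundle whose Euler class is the identity in $H^2(B;\Gamma)=\operatorname{Hom}(\Gamma,\Gamma)$. It has dimension $\ell+4$, and the homotopy sequence shows that $P$ is $2$-connected.

Choose a connection $\theta$ with harmonic curvature $\Omega$. Then $\xi_0^*\Omega=\zeta\Omega$. Over a simply connected base, a torus bundle with connection is determined by its curvature. So $\xi_0$ lifts to a diffeomorphism $\xi$ of $P$ that conjugates the action of $\T$ by $\zeta$ and satisfies $\xi^*\theta=\zeta\theta$. The power $\xi^\ell$ is a gauge transformation preserving $\theta$, hence an element of $\T$. It is fixed by $\zeta$, and the fixed subgroup of $\T$ has order $\ell$. So $\xi$ has order $\ell$ or $\ell^2$.

Since $p\equiv1\pmod\ell$, the $p$-torsion of $\T$ contains an eigenline $A$ of $\zeta$, and the eigenvalue has order $\ell$. Thus $G=A\rtimes\langle\xi\rangle$ is a $(p,\ell)$-group. It acts freely on $P$, because each element either lies in $\T$ or covers a map of $B$ without fixed points. We set $M_0=P/G$.

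It remains to find an invariant Ricci-positive metric on $P$. We follow the method of Gilkey, Park and Tuschmann \cite{GPT}. Fix a $\zeta$-invariant inner product on $\mathfrak t$. In a local orthonormal frame of $B$, define
\[
Q:=\tfrac14\sum_{i,j}\Omega_{ij}\otimes\Omega_{ij}\colon B\to\operatorname{Sym}^2\mathfrak t .
\]
Its mean $\overline Q$ is positive definite, since the components of $\Omega$ are linearly independent in cohomology. Let $\Psi$ be the solution of $\frac12\Delta\Psi=Q-\overline Q$ with mean zero. By uniqueness, $\Psi$ is equivariant, so the metric
\[
g_B+\epsilon^2\big\langle(1+\epsilon^2\Psi)\theta,\theta\big\rangle
\]
is $G$-invariant. We use the formulas for the Ricci tensor of an invariant metric on a torus bundle \cite[Section 4]{Lo10}, in an orthonormal frame. The horizontal block is $\Ric_B+O(\epsilon^2)$. The mixed block is $O(\epsilon^3)$, because $\Omega$ is co-closed. The vertical block is
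\[
\epsilon^2\big(Q-\tfrac12\Delta\Psi\big)+O(\epsilon^4)=\epsilon^2\overline Q+O(\epsilon^4).
\]
So the Ricci curvature is positive for small $\epsilon$.
\end{proof}

\section{Proof of the main results}\label{s:proofs}

\subsection{Proof of Theorem \ref{thmA}}

We normalize the measures on universal covers to be probability measures.

\proofpart{I}{Choice of the prime}
Put $k=\ell-1$, and let $\Lambda=\Lambda(N,k)$ be given by Corollary \ref{c:short}. Since $N<2k$, there is an integer $Q\geq2$ with
\begin{equation}\label{e:Q}
Q^{2k}>(4kQ\Lambda+1)^N .
\end{equation}
Let $\zeta=e^{2\pi i/\ell}$. Let $S\subset\Z[\zeta]$ be the finite set of numbers $\sum_{i<k}\alpha_i\zeta^i$, where the integers $\alpha_i$ satisfy $|\alpha_i|<Q$ and are not all zero. Since $1,\zeta,\dots,\zeta^{k-1}$ are linearly independent over $\mathbb Q$, we have $0\notin S$.

Choose a number field that contains the $\ell\mu$-th roots of unity and a $\mu$-th root of every element of $S$. Infinitely many primes split completely in this field. Let $p$ be one of them that divides neither $\ell\mu$ nor the norm of any element of $S$. Then $p\equiv1\pmod{\ell\mu}$, and every ring homomorphism $\Z[\zeta]\to\F_p$ sends $S$ to non-zero $\mu$-th powers.

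\proofpart{II}{Existence of the type}
Take an $\RCD(0,N)$-structure on $X$, and let $Y$ be its lift. Apply Corollary \ref{c:short} to the isometries $1,\xi,\dots,\xi^{k-1}$, obtaining $y$ and $U$. Let $a$ and $b$ be shortest elements at two points of $U$, possibly equal. Then
\[
|\omega^ia|_y\leq\Lambda\sigma(y)\quad\text{and}\quad|\omega^ib|_y\leq\Lambda\sigma(y)\qquad(0\leq i<k).
\]
Consider the $Q^{2k}$ expressions
\[
\sum_{i<k}\alpha_i\omega^ia+\sum_{i<k}\beta_i\omega^ib,\qquad\alpha_i,\beta_i\in\{0,\dots,Q-1\}.
\]
By the triangle inequality, each of them has displacement at most $2kQ\Lambda\sigma(y)$ at $y$. By \eqref{e:pack} and \eqref{e:Q}, two of them are equal in $A$.

Subtracting, we get $\bar\alpha a=\bar\beta b$, where $\alpha,\beta\in S\cup\{0\}$ are not both zero, and the bar denotes the homomorphism $\zeta\mapsto\omega$. Elements of $S$ have non-zero image, so both $\alpha$ and $\beta$ lie in $S$. Their images are $\mu$-th powers, so $a$ and $b$ belong to the same class. Hence $U\subset E_\cc$ for a single class $\cc$, which proves (i).

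\proofpart{III}{Stability}
Let $\cc=\tau(\dd_\infty,\m_\infty)$. For some $\eta>0$, the open set
\[
O:=\Big\{x:\ \min_{a\in\cc}|a|_x+\eta<\min_{a\notin\cc,\,a\neq0}|a|_x\Big\}\subset(\tilde X,\tilde\dd_\infty)
\]
has measure greater than $1/2$. By weak convergence, so does $F_i^{-1}(O)$ with respect to $\tilde\m_i$, for large $i$. The displacement of $a$ at $x$ for $\tilde\dd_i$ differs by at most $\epsilon_i$ from that of $\psi_i(a)$ at $F_i(x)$ for $\tilde\dd_\infty$. So, once $2\epsilon_i<\eta$, the set $F_i^{-1}(O)$ is contained in the set $E_{\psi_i^{-1}(\cc)}$ of the $i$-th structure. This proves (ii).\qed

\subsection{Proof of Theorem \ref{thmB}}

Choose a prime $\ell$ with
\[
\ell+6\leq n<2(\ell-1).
\]
For $17\leq n\leq55$, one of $11,13,17,23,29$ works. For larger $n$, use the fact that $(x,6x/5)$ contains a prime whenever $x\geq25$ \cite{Nag}, with $x=(n+3)/2$.

Let $p$ be given by Theorem \ref{thmA} with $N=n$. Let $M_0$ be given by Proposition \ref{p:M0}, and write $G=\pi_1(M_0)=A\rtimes\langle\xi\rangle$. Put $d=\ell+4$ and $q=n-d\geq2$. As $d\leq n$, the manifold $M_0$ is an $\RCD(0,n)$ space, so it has a type $\cc_0$.

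\proofpart{I}{The manifold}
Choose a prime $p'\equiv1\pmod p$ and an injective character $\chi\colon A\to\F_{p'}^\times$. Let $\Pi$ be the finite $G$-module induced from $\chi$. It has the following rigidity property.

\smallskip
$(\ast)$ \emph{If $\psi\in\operatorname{Aut}(G)$ and $\Pi$ has a $\psi$-equivariant additive automorphism, then $\psi$ preserves every class.}
\smallskip

\noindent Indeed, the characters of $A$ that occur in $\Pi$ are the maps $a\mapsto\chi(\omega^ia)$, and $\psi$ must permute them. So $\psi$ acts on $A$ by a power of $\omega$.

There is a finite $3$-complex $K$ with $\pi_1(K)=G$ and $\pi_2(K)\cong\Pi$. To build it, start from a presentation complex and kill its $\pi_2$ by $3$-cells. Then add $2$-spheres and $3$-cells according to a finite presentation of the module $\Pi$. We may take $K$ simplicial and embedded in $\R^d$. Let $W$ be a smooth regular neighbourhood of $K$, and set
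\[
M:=\partial(W\times D^{q+1}).
\]
By general position, $\pi_1(M)=G$ and $H_2(\tilde M)=\pi_2(M)\cong\Pi$ as $G$-modules.

\proofpart{II}{Metrics of every type}
For $\lambda\in\F_p^\times$, let $\alpha_\lambda$ be the automorphism of $G$ that multiplies $A$ by $\lambda$ and fixes $\xi$. Since $\pi_2(M_0)=0$ and $\dim K\leq3$, there is a map $\iota\colon W\to M_0$ that induces $\alpha_\lambda$.

Since $G$ has odd order and $\pi_2(M_0)=0$, we have $H^1(M_0;\Z/2)=H^2(M_0;\Z/2)=0$. A vector bundle of rank $d$ over a $3$-complex with $w_1=w_2=0$ is trivial. So $\iota^*TM_0$ is trivial, as is $TW$. By the immersion theorem for open manifolds \cite{Ph}, $\iota$ is homotopic to an immersion. Because $2\dim K<d$, we may assume that this immersion is injective on $K$, and hence near $K$. Shrinking $W$ towards $K$, we obtain an embedding $W\subset M_0$ that induces $\alpha_\lambda$.

The pair $(M_0,W)$ is $2$-connected. Let $W^c$ be the closure of the complement of $W$. By general position, $\partial W$ and $W^c$ both have fundamental group $G$. Excision in the universal cover and the Hurewicz theorem then show that $(W^c,\partial W)$ is $2$-connected. In dimension at least $6$, this implies that $W^c$ is built on $\partial W$ from handles of index at least $3$ \cite{Wa71}.

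Thus $W$ is obtained from $M_0$, up to isotopy, by successively deleting tubular neighbourhoods of the cocores of these handles. The codimension of a cocore is the index of its handle. Starting from the admissible pair $(g_{M_0},0)$, repeated application of Proposition \ref{p:remove} gives an admissible pair on $W$ of type $\lambda^{-1}\cc_0$.

As $\lambda$ varies, all $\mu$ classes occur. Proposition \ref{p:close} now yields Ricci-positive metrics $g_1,\dots,g_\mu$ on $M$ that have pairwise distinct types and satisfy (i).

\proofpart{III}{The type is locally constant on the moduli space}
An isomorphism between two $\RCD(0,n)$-structures on $M$ is a homeomorphism of $M$. Its lift to $\tilde M$ is equivariant with respect to some $\psi\in\operatorname{Aut}(G)$, and induces a $\psi$-equivariant automorphism of $H_2(\tilde M)=\Pi$. By $(\ast)$, the two structures have the same type. So $\tau$ is well defined on $\M_{0,n}(M)$. To prove (ii), it remains to show that $\tau$ is locally constant.

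Let $(M,\dd_i,\m_i)\to(M,\dd_\infty,\m_\infty)$, and let $F_i$ and $\psi_i$ be as in Theorem \ref{t:MN}. By Theorem \ref{thmA}(ii), it suffices to show that $\psi_i$ preserves every class for large $i$.

First, we make $F_i$ continuous. Embed $\tilde M$ equivariantly in an orthogonal representation of $G$. Replace $F_i(x)$ by the average of $F_i$ with respect to the measure $\max(0,1-i\,\tilde\dd_i(x,\cdot))\,\tilde\m_i$, followed by the nearest point projection to $\tilde M$. For large $i$, the new maps are defined, continuous and $\psi_i$-equivariant. Their uniform distance to the old maps tends to zero, so they are still $\epsilon_i$-isometries with $\epsilon_i\to0$.

Next, we show that $F_i$ has degree $\pm1$. We use two results on non-collapsed spaces.
\begin{itemize}
\item[(N1)] An $\RCD(0,n)$ space of Hausdorff dimension greater than $n-1$ has as its measure a constant multiple of $\mathcal H^n$, and $\R^n$ is its only tangent cone at almost every point \cite{DPG,BGHZ}.
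\item[(N2)] For every $\eta>0$ there is $\delta>0$ with the following property. Suppose that a ball $B_{4r}(y)$ in such a space is $\delta r$-close to a Euclidean $n$-ball in the pointed Gromov--Hausdorff sense. Then there is an open embedding $\Phi$ of the Euclidean ball $B_r(0)$, with image containing $B_{r/2}(y)$, that distorts distances by at most $\eta r$ and satisfies $\dd(\Phi(0),y)\leq\eta r$. This is the Reifenberg theorem of \cite[Appendix 1]{CC}, which applies here by \cite{DPG}; see also \cite{KM}.
\end{itemize}
Hausdorff dimension is at least topological dimension, so (N1) applies to all our structures on $\tilde M$. Fix a small $\eta$. Choose a point $y$ and a radius $r$ such that the ball $B_{4r}(y)$ for $\tilde\dd_\infty$ is $\delta r/2$-close to a Euclidean ball. Choose $y_i$ with $F_i(y_i)\to y$. For large $i$, (N2) gives charts $\Phi$ at $y$ and $\Phi_i$ at $y_i$.

The map $\Phi^{-1}\circ F_i\circ\Phi_i$ is defined on $\overline B_{r/4}(0)$. It distorts distances, and moves the origin, by $O(\eta r)$. If $\eta$ is small enough in terms of $n$, it is within $r/8$ of a linear isometry, so it has degree $\pm1$ over the origin. Moreover, $F_i^{-1}(\Phi(0))\subset\Phi_i(B_{r/4}(0))$, because $F_i$ has small distortion. Hence $\deg F_i=\pm1$.

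By Poincar\'e duality, a map of degree $\pm1$ between closed oriented manifolds is surjective on homology. So $F_i$ induces a $\psi_i$-equivariant surjection of $H_2(\tilde M)=\Pi$ onto itself. It is bijective because $\Pi$ is finite. By $(\ast)$, $\psi_i$ preserves every class. This concludes the proof.\qed

\subsection{Proof of Theorem \ref{thmC}}

Let $\Lambda=\Lambda(n,1)$ be given by Corollary \ref{c:short}. Choose a prime $\ell>2(2\Lambda+1)^n$ and a prime $p\equiv1\pmod\ell$. Let $A=\Z/p$, and let $C_\ell=\Z/\ell$ act on $A$ non-trivially. This action is free on $A\setminus\{0\}$.

\proofpart{I}{The manifold}
Let $K'$ be a finite $2$-complex with fundamental group $A\rtimes C_\ell$, and let $K$ be its cover with fundamental group $A$. Two finite $2$-complexes with isomorphic fundamental groups become simple homotopy equivalent after wedging with suitable numbers of $2$-spheres \cite{Wh}. Adding one sphere to $K'$ adds $\ell$ spheres to $K$. So we may assume that $K$ is simple homotopy equivalent to the manifold $W$ obtained from the lens space $L(p,1)$ by removing some positive number of open balls.

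Let $V'$ be a regular neighbourhood of $K'$ in $\R^{n+1}$, and let $V$ be the cover corresponding to $K$. Both $V$ and $W\times D^{n-2}$ are parallelizable thickenings of $K$, of dimension $n+1\geq6$. In these dimensions, a thickening of a $2$-complex is determined by its stable tangent bundle \cite{Wa66}. Hence
\[
M:=\partial V\cong\partial(W\times D^{n-2}).
\]
This manifold has fundamental group $A$. It carries a Ricci-positive metric, by Proposition \ref{p:remove} and Proposition \ref{p:close} with $q=n-3\geq2$.

The manifold $\partial V'$ is obtained from $S^n$ by surgeries of codimension at least $n-1\geq3$. So it has a metric of positive scalar curvature \cite{GL}. Its lift $g_0\in\mathcal R^{\scal>0}(M)$ is fixed by the deck group $C_\ell$ of $M\to\partial V'$.

\proofpart{II}{An equivariant map to a sphere}
Given a metric $g$ on $M$, let $\m$ be the normalized volume of $\tilde M$. For $a\in A\setminus\{0\}$, put
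\[
w_a(x):=\max\Big(0,\,2-\frac{|a|_x}{\sigma(x)}\Big),\qquad
\pi_g(a):=\int_{\tilde M}\frac{w_a}{\sum_{b\neq0}w_b}\,d\m .
\]
Then $\pi_g$ is a probability vector in $\R^{A\setminus\{0\}}$. It depends continuously and $C_\ell$-equivariantly on $g$.

Suppose that $\Ric_g\geq0$, and apply Corollary \ref{c:short} with $\xi_1=\mathrm{id}$. It shows that $\pi_g$ gives mass at least $3/4$ to the set $\{a:|a|_y\leq\Lambda\sigma(y)\}$. By \eqref{e:pack}, this set has at most $(2\Lambda+1)^n$ elements, so some entry of $\pi_g$ exceeds $1/\ell$. In particular, $\pi_g$ is not fixed by $C_\ell$.

Projecting $\pi_g$ onto the orthogonal complement of the fixed subspace and normalizing, we get a continuous equivariant map
\[
\mathcal R^{\Ric\geq0}(M)\longrightarrow S^D ,
\]
where $S^D$ is the unit sphere of that complement. Since $\ell$ is prime, $C_\ell$ acts freely on $S^D$.

\proofpart{III}{Conclusion}
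Choose an odd number $j>D$, and give $S^j$ a free linear action of $C_\ell$. The constant map $S^j\to\mathcal R^{\scal>0}(M)$ with value $g_0$ is equivariant. Suppose that the inclusion $\mathcal R^{\Ric>0}(M)\hookrightarrow\mathcal R^{\scal>0}(M)$ were a weak equivalence. Working over one free orbit of cells at a time, we could deform the constant map equivariantly into $\mathcal R^{\Ric>0}(M)$. By Part II, this would give an equivariant map $S^j\to S^D$ between spheres with free $C_\ell$-actions. Since $j>D$, this contradicts the Borsuk--Ulam theorem \cite{Do}.\qed

\section*{Appendix}

The model of Lemma \ref{l:model} is a perturbation of a multiply warped metric of Schwarzschild type.

\begin{proof}[Proof of Lemma \ref{l:model}]
Let $\alpha,\beta,\upsilon$ be functions of $s\in(0,2]$, and put $\Sigma=j\alpha+m\beta+2\upsilon$. Consider
\[
\bar g=e^{2\Sigma}ds^2+e^{2\alpha}dx^2+e^{2\beta}g_{S^m},\qquad\mathsf f=-2\upsilon .
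\]
The tensor $\Ric^2_{\mathsf f}$ is the horizontal part of the Ricci tensor of $\bar g+e^{2\upsilon}g_{\R^2}$, so it is diagonal. Its eigenvalues in the directions of $\R^j$, of $S^m$ and of $\partial_s$ are $e^{-2\Sigma}$ times, respectively,
\[
-\alpha'',\qquad(m-1)e^{2\Sigma-2\beta}-\beta'',\qquad-\Sigma''+\Sigma'^2-j\alpha'^2-m\beta'^2-2\upsilon'^2 .
\]

Put $U=j\alpha+2\upsilon$ and $\Theta=-\log((m-1)\sinh s)$, and choose $\beta=(\Theta-U)/(m-1)$. Then $\Sigma=\Theta+\beta$, $\Theta''=(m-1)^2e^{2\Theta}$ and $\Theta'^2-\Theta''=1$. The three expressions become
\begin{equation}\label{e:three}
-\alpha'',\qquad\frac{U''}{m-1},\qquad\frac{m+U''-U'^2}{m-1}-j\alpha'^2-2\upsilon'^2 .
\end{equation}
For a small $\epsilon>0$, take
\[
\alpha=\epsilon\sqrt s,\qquad U=-\tfrac{11}{10}s-\epsilon\sqrt s ,
\]
which determines $\upsilon$. The first two expressions in \eqref{e:three} are positive multiples of $s^{-3/2}$. The third, multiplied by $m-1$, equals
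\[
m-\frac{121}{100}\cdot\frac{m+1}2+\frac\epsilon4s^{-3/2}+O\big(\epsilon s^{-1/2}+\epsilon^2s^{-1}\big).
\]
The constant term is positive because $m\geq2$. By Young's inequality, the error is at most this constant plus $C\epsilon^2s^{-1}$. For small $\epsilon$, the whole expression is therefore at least $\frac\epsilon8s^{-3/2}$ on $(0,2]$. Hence
\begin{equation}\label{e:lower}
\Ric^2_{\mathsf f}\geq c\,e^{-2\Sigma}s^{-3/2}\,\bar g .
\end{equation}
At $s=2$ we have $\alpha'>0$ and $(m-1)\beta'>\frac{11}{10}-\coth2>0$. So the boundary is strictly convex, which is (iii).

Finally, define $r$ by
\[
\tanh\frac s2=w:=\frac{r^{1-m}}{2(m-1)},
\]
and let $r_0$ correspond to $s=2$. Then $e^\Theta=(1-w^2)r^{m-1}$ and $|ds|=(m-1)\sinh s\,dr/r$. It follows that $\bar g=\mathsf a^2dx^2+\mathsf b^2dy^2$, with
\[
\mathsf a=e^\alpha\geq1,\qquad\mathsf b^{m-1}=e^{-U}(1-w^2)\geq e^s(1-w^2)=(1+w)^2\geq1 .
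\]
The functions $\mathsf a-1$, $\mathsf b-1$ and $\mathsf f$ are analytic in $\sqrt w$, which is a constant multiple of $r^{-\nu}$, and they vanish at $w=0$. This gives (i). Since $e^{-\Sigma}=(m-1)\sinh s/(r\mathsf b)$, the coefficient in \eqref{e:lower} is comparable to $r^{-2}\sqrt s$, hence to $r^{-2-\nu}$. This gives (ii).
\end{proof}

\end{document}
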